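\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{conv}[thrm]{Convention}

\newcommand{\R}{\mathbb R}
\newcommand{\Orb}{\mathcal O}
\newcommand{\Nor}{\mathcal N}

\begin{document}

\begin{abstract}
We prove that every $Sp(2)Sp(1)$ structure on a compact connected eight-manifold can be deformed to a smooth structure whose fundamental 4-form is closed and lies in any prescribed cohomology class of positive square. These structures satisfy the parametric h-principle, which classifies them up to deformation. In dimensions twelve and higher, by contrast, a closed fundamental 4-form is parallel.
\end{abstract}

\title[Eight-manifolds with a closed fundamental 4-form]{Existence and classification of closed quaternionic 4-forms on compact eight-manifolds}
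\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

An $Sp(n)Sp(1)$ structure on a $4n$-dimensional manifold consists of a Riemannian metric and a rank three bundle $\mathbf Q$ of endomorphisms, spanned locally by orthogonal almost complex structures with $I_1I_2=-I_2I_1=I_3$. If $\omega_1,\omega_2,\omega_3$ are the corresponding 2-forms, the \emph{fundamental 4-form}
\[
\Omega=\omega_1\wedge\omega_1+\omega_2\wedge\omega_2+\omega_3\wedge\omega_3
\]
is defined globally, and for $n\ge2$ it determines the structure. The manifold is quaternionic K\"ahler when $\Omega$ is parallel. We call the structure \emph{closed} when $d\Omega=0$. This is the quaternionic counterpart of a symplectic structure.

Swann \cite{Sw} proved that for $n\geq3$ every closed structure is quaternionic K\"ahler. Ivanov and Vassilev \cite{IV} found the corresponding theorem in quaternionic contact geometry: from dimension eleven on, the fundamental 4-form is closed precisely on the qc-Einstein manifolds. They asked what happens in dimension seven, and pointed to the failure of Swann's theorem in dimension eight as a related phenomenon. A seven-dimensional example with non-zero torsion was later given in \cite{CFS}.

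The first compact closed structure which is not quaternionic K\"ahler is due to Salamon \cite{Sal2} and lives on a nilmanifold. Non-compact examples built from quaternionic contact manifolds appear in \cite{AFISUV}. Conti and Madsen \cite{CM} obtained further compact locally homogeneous examples. They also report on Bryant's Cartan--K\"ahler analysis, according to which local solutions are plentiful. Conti, Madsen and Salamon \cite{CMS} found simply connected examples by deforming the Wolf space $G_2/SO(4)$. The Einstein case is the subject of \cite{Fo}. The compact examples just listed all rely on symmetry, and they leave open the basic question of which compact eight-manifolds carry a closed structure.

There are two evident necessary conditions. The manifold must admit an $Sp(2)Sp(1)$ structure, which is a question of obstruction theory studied in \cite{CV}. It must also have a class in $H^4(M;\R)$ of positive square, because $\Omega\wedge\Omega$ is a volume form. Our main result is that these conditions are sufficient.

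\begin{thrm}\label{main1}
Let $M$ be a compact connected eight-manifold without boundary, with an $Sp(2)Sp(1)$ structure $\Omega$, and oriented by $\Omega\wedge\Omega$. For a closed 4-form $\alpha$ on $M$ the following conditions are equivalent:
\begin{enumerate}
\item[i)] $\int_M\alpha\wedge\alpha>0$;
\item[ii)] $\alpha$ is cohomologous to the fundamental 4-form of a closed $Sp(2)Sp(1)$ structure inducing the given orientation;
\item[iii)] there are smooth 3-forms $\beta$, arbitrarily small in $C^0$, such that $\alpha+d\beta$ is the fundamental 4-form of a smooth $Sp(2)Sp(1)$ structure homotopic to $\Omega$.
\end{enumerate}
In particular, $\Omega$ is homotopic to a closed structure if and only if $b_4^+(M)>0$.
\end{thrm}

The construction works in families, and so it also classifies closed structures up to deformation. Let $\mathcal S(M)$ be the space of smooth $Sp(2)Sp(1)$ structures inducing a given orientation, with the $C^\infty$ topology. Let $\mathcal S_{cl}(M)$ be the subspace of closed ones.

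\begin{thrm}\label{main2}
For every compact connected oriented eight-manifold without boundary, the map
\[
\mathcal S_{cl}(M)\longrightarrow \mathcal S(M)\times\{a\in H^4(M;\R):\ a^2[M]>0\},\qquad \Omega\mapsto(\Omega,[\Omega]),
\]
is a weak homotopy equivalence. In particular, two closed structures are joined by a path of closed structures if and only if they are homotopic as $Sp(2)Sp(1)$ structures and their classes lie in the same component of the positive cone.
\end{thrm}

\begin{cor}\label{examples}
\begin{enumerate}
\item[a)] Every finitely presented group is the fundamental group of infinitely many compact eight-manifolds with a closed, non-parallel $Sp(2)Sp(1)$ structure.
\item[b)] If $Y$ is a compact connected spin seven-manifold without boundary, then $Y\times S^1$ has a closed $Sp(2)Sp(1)$ structure if and only if $b_3(Y)>0$.
\end{enumerate}
\end{cor}

The proof uses convex integration in the sense of Nash \cite{Na} and Gromov \cite{Gr}. This method has given h-principles for several kinds of closed stable forms, for instance coclosed $G_2$ structures \cite{CN,Ma}. Those relations are open and ample, and ours is neither. The fundamental 4-forms make up a submanifold of codimension $19$ in $\Lambda^4\R^8$, and the inequality $\Omega\wedge\Omega>0$ confines each principal slice to a half-space.

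We deal with this in three steps. First, a subgroup $SO(3)\subset Sp(2)Sp(1)$ produces parabolas of fundamental forms with axes in sufficiently many directions. They come from nilpotent endomorphisms; a related device, producing straight lines of fundamental forms, was used in \cite{CMS}. Second, helical waves move the density $\Omega\wedge\Omega$ around the manifold, so that only its integral matters. These two steps give closed forms which are close to fundamental forms. Third, an iteration of the kind used in \cite{Na,CDS} makes the error small in a H\"older norm, and an elliptic equation removes it. This equation is modelled on Joyce's treatment of $Spin(7)$ structures \cite{Jo}. It is the reason why our solutions are smooth.

\begin{rmrk}
The argument starts from the fact that the restriction of $\Omega$ to a hyperplane has an open orbit under the general linear group. This is special to dimension eight, in agreement with Swann's theorem.
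\end{rmrk}

\textbf{Organization of the paper.} Section~\ref{s:review} collects the facts we need about the fundamental 4-form and about split $G_2$ forms. The parabolas are constructed in Section~\ref{s:shears}. Approximate solutions are obtained in Section~\ref{s:approx} and made exact in Section~\ref{s:exact}. The results stated above are deduced in Section~\ref{s:proofs}.

\begin{conv}\label{conven}
\begin{enumerate}
\item[a)] We write $\Phi^2=\Phi\wedge\Phi$. A form $\Phi$ is \emph{divisible} by a covector $\xi\neq0$ if $\xi\wedge\Phi=0$. The triple $(i,j,k)$ in Section~\ref{s:review} is a cyclic permutation of $(1,2,3)$.
\item[b)] The manifold $M$ is compact, connected, oriented, without boundary and of dimension eight. It carries a fixed background metric, which defines the $C^r$ norms $\|\cdot\|_r$.
\item[c)] The parameter space $P$ is a closed Euclidean ball, possibly a point, and $P^\circ$ is either $P$ or its interior. We put $\mathsf d=\dim(P\times M)$. A \emph{family} of forms is a continuous map from $P$ to the smooth forms with the $C^\infty$ topology. In Sections~\ref{s:approx} and \ref{s:exact} all forms are families, estimates are uniform in $p\in P$, and derivatives are taken along $M$ only. Homotopies of families are stationary outside a compact subset of $P^\circ$.
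\end{enumerate}
\end{conv}

\section{The fundamental 4-form in dimension eight}\label{s:review}

Let $V=\R^8$ with orthonormal coframe $e^0,\dots,e^3,f^0,\dots,f^3$, and let $\Lambda^q=\Lambda^qV^*$. With $\omega_i'=e^{0i}+e^{jk}$ and $\omega_i''=f^{0i}+f^{jk}$, the model form is
\begin{equation}\label{model}
\Omega_0=\sum_{i=1}^3(\omega_i'+\omega_i'')^2=6e^{0123}+6f^{0123}+2\sum_{i=1}^3\omega_i'\wedge\omega_i''.
\end{equation}
It is self-dual, and its stabilizer in the general linear group is $K=Sp(2)Sp(1)$, see \cite{Sal1}. The group $K$ is transitive on the unit sphere, with isotropy group $SO(4)$.

The group $G=GL^+(V^*)$ acts on forms by algebra automorphisms, and its Lie algebra $V^*\otimes V$ acts by the derivations $(\theta\otimes u)\Phi=\theta\wedge\iota_u\Phi$. Put $\Orb=G\,\Omega_0$. Each $\Omega\in\Orb$ determines a metric $g_\Omega$. We denote by $\Nor_\Omega$ the $g_\Omega$-orthogonal complement of $T_\Omega\Orb$ in $\Lambda^4$. A $G$-invariant subset of $\Lambda^4$ defines a subbundle of $\Lambda^4T^*M$, for which we use the same letter. Thus $\mathcal S(M)$ is the space of sections of $\Orb$.

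\begin{lemma}\label{tube}
\begin{enumerate}
\item[a)] We have $\Nor_{\Omega_0}\subset\Lambda^4_+$. There is a smooth $K$-equivariant map $F$ from a neighbourhood of $0$ in $\Lambda^4_-$ to $\Lambda^4_+$ such that $F(\gamma)=O(|\gamma|^2)$ and $\Omega_0+\gamma+F(\gamma)\in\Orb$.
\item[b)] For small $\varepsilon$, the map $(\Omega,\nu)\mapsto\Omega+\nu$, where $\Omega\in\Orb$, $\nu\in\Nor_\Omega$ and $|\nu|_{g_\Omega}<\varepsilon$, is a diffeomorphism onto a $G$-invariant open set $\Orb_\varepsilon\subset\Lambda^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
A trace-free symmetric endomorphism $h$ anticommutes with the Hodge star on $\Lambda^4$. Hence $h\mapsto h\Omega_0$ takes values in $\Lambda^4_-$. This map is injective, since $K\subset SO(8)$, and both spaces have dimension $35$. Near $\Omega_0$ the submanifold $\{e^h\Omega_0\}$ is therefore a graph over its tangent space $\Lambda^4_-$. This proves a).

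The map in b) is equivariant, and it is a local diffeomorphism for small $\varepsilon$. Suppose $A(\Omega_0+\nu)=\Omega_0+\nu'$ with $\nu,\nu'\in\Nor_{\Omega_0}$ small. Write $A=cRe^h$ with $c>0$, $R\in SO(8)$ and $h$ as above, and let $\Phi_s=e^{sh}(\Omega_0+\nu)$. Both $\Phi_0$ and $\Phi_1$ are self-dual, so the derivative of $|\Phi_s|^2$ vanishes at $s=0$ and at $s=1$. The second derivative is $4|h\Phi_s|^2$. Thus $h(\Omega_0+\nu)=0$, and $h=0$ because $\nu$ is small. Now $c$ is close to $1$, and the ordinary tubular neighbourhood theorem for $\R_+SO(8)\Omega_0$ gives $A\Omega_0=\Omega_0$. This proves injectivity.
\end{proof}

For $\Phi\in\Orb_\varepsilon$ we write this decomposition as $\Phi=\Pi\Phi+\nu(\Phi)$.

By \eqref{model}, the restriction of $\Omega_0$ to $\ker e^0$ is
\[
\psi=6f^{0123}+2\sum_{i=1}^3e^{jk}\wedge\omega_i''.
\]
After rescaling the coframe, this is obtained from the $G_2$ 4-form $f^{0123}-\sum e^{jk}\wedge\omega_i''$ by multiplying each $e^i$ by $\sqrt{-1}$. It is therefore the 4-form of the imaginary split octonions, cf.\ \cite{CM}. We call a 4-form on a seven-dimensional space \emph{split} if it is linearly equivalent to $\psi$.

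We use the following standard facts. Part ii) is the same statement, after complexification, as for the compact group \cite[Section~5.2]{Br}. The planes in iii) are those on which the cross product vanishes, that is, the two-dimensional null subalgebras; see \cite{BH}.

\begin{thrm}\label{g2}
Let $\psi$ be a split 4-form on $\R^7$.
\begin{enumerate}
\item[i)] The $GL(7,\R)$-orbit of $\psi$ is open. The identity component of its stabilizer is the split group $G_2^*$, whose maximal compact subgroups are isomorphic to $SO(4)$.
\item[ii)] The space $\Lambda^2_{14}=\{\sigma\in\Lambda^2(\R^7)^*:\sigma\wedge\psi=0\}$ is irreducible. The products of its elements with 1-forms span $\psi^\perp=\{\gamma\in\Lambda^3(\R^7)^*:\gamma\wedge\psi=0\}$.
\item[iii)] The planes $\langle\theta_1,\theta_2\rangle$ of covectors with $\theta_1\wedge\theta_2\wedge\psi=0$ form one $G_2^*$-orbit, with parabolic stabilizer. Hence every maximal compact subgroup is transitive on them.
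\end{enumerate}
\end{thrm}

We fix $\varepsilon_0$ so small that Lemma~\ref{tube} applies, and that every $\Phi\in\Orb_{\varepsilon_0}$ satisfies $\Phi^2>0$ and has split restriction to every hyperplane.

\section{Parabolas of fundamental forms}\label{s:shears}

A \emph{shear} of a 4-form $\Phi$ is a pair $(\zeta,N)$ with
\[
N=\theta_1\otimes u_1+\theta_2\otimes u_2,\qquad \zeta\wedge N\Phi=0,
\]
where $\zeta,\theta_1,\theta_2$ are independent covectors annihilating the vectors $u_1$ and $u_2$. As derivations, the two summands of $N$ commute and have square zero. Hence
\begin{equation}\label{parabola}
e^{sN}\Phi=\Phi+sN\Phi+s^2D,\qquad D=\tfrac12N^2\Phi=\theta_1\wedge\theta_2\wedge\iota_{u_2}\iota_{u_1}\Phi.
\end{equation}
We call $D$ the \emph{axis} of the shear. Multiplying $N$ by $c$ multiplies the axis by $c^2$. Since $N\zeta=0$, the axis is divisible by $\zeta$, and so by every covector in $\langle\zeta,\theta_1,\theta_2\rangle$. Squaring \eqref{parabola} and using $\det e^{sN}=1$, we also find $D\wedge\Phi=0$.

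\begin{lemma}\label{persist}
Let $(\zeta,N)$ be a shear of $\Phi_0\in\Orb_{\varepsilon_0}$. For $\Phi$ near $\Phi_0$ there is $A(\Phi)\in G$, smooth in $\Phi$, such that $A(\Phi_0)=1$, $A\zeta=\zeta$, and $(\zeta,ANA^{-1})$ is a shear of $\Phi$.
\end{lemma}

\begin{proof}
The restriction of $\Phi_0$ to $\ker\zeta$ has an open orbit. We can therefore choose $A$ fixing $\zeta$ with $\zeta\wedge\Phi=A(\zeta\wedge\Phi_0)$. Then $\zeta\wedge ANA^{-1}\Phi=AN(\zeta\wedge\Phi_0)=0$.
\end{proof}

For $\Phi\in\Orb_{\varepsilon_0}$ and a covector $\xi\ne0$ consider the $34$-dimensional space
\[
Z(\Phi,\xi)=\{E\in\Lambda^4:\ \xi\wedge E=0,\ \ \Phi\wedge E=0\}.
\]
The next proposition is the algebraic basis of the paper. In it the covectors $\zeta_j$ are allowed to differ from $\xi$.

\begin{prop}\label{span}
There are $\varepsilon_1\in(0,\varepsilon_0)$, an integer $m$ and a constant $C$ with the following property. For $\Phi\in\Orb_{\varepsilon_1}$, $\xi\neq0$ and $E\in Z(\Phi,\xi)$, there are shears $(\zeta_j,N_j)$ of $\Phi$, $1\le j\le m$, whose axes $D_j$ satisfy
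\[
E=\sum_{j=1}^mD_j,\qquad \xi\wedge D_j=0,\qquad |N_j|^2\le C|E|,
\]
the norms being those of $g_{\Pi\Phi}$.
\end{prop}

\begin{proof}
\emph{Step 1: an explicit shear of $\Omega_0$.} Map $SU(2)$ to $Sp(2)\times Sp(1)$ by the representations $S^3\mathbb C^2$ and $\mathbb C^2$. Since $S^3\mathbb C^2\otimes\mathbb C^2=S^2\mathbb C^2\oplus S^4\mathbb C^2$, we obtain a subgroup $SO(3)\subset K$ under which
\[
V^*=U\oplus W
\]
with irreducible summands of dimensions $3$ and $5$. We identify vectors with covectors, and $W$ with the harmonic quadratic polynomials in $x,y,z$. An orthonormal basis of $W$ is
\[
w_1=xz,\quad w_2=yz,\quad w_3=xy,\quad w_4=\tfrac12(x^2-y^2),\quad w_5=\tfrac1{2\sqrt3}(2z^2-x^2-y^2).
\]
The generators $y\partial_z-z\partial_y$, $z\partial_x-x\partial_z$, $x\partial_y-y\partial_x$ are the following elements of $\Lambda^2W$:
\[
J_1=w_{13}-w_2\wedge(w_4+\sqrt3w_5),\quad J_2=-w_{23}+w_1\wedge(\sqrt3w_5-w_4),\quad J_3=-w_{12}+2w_{34}.
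\]
They satisfy
\begin{equation}\label{J}
w_1\wedge J_2=w_2\wedge J_1=-w_{123},\qquad w_{12}\wedge J_3=2w_{1234}.
\end{equation}
Let $\theta_1,\theta_2,\theta_3$ be the corresponding orthonormal basis of $U\cong\mathfrak{so}(3)$.

Decompose $\Omega_0$ into its components in $\Lambda^qU\otimes\Lambda^{4-q}W$. Each of them is invariant. Those with $q=0$ and $q=3$ vanish, because $W$ has no invariant vector. The module $\Lambda^3W\cong\Lambda^2W$ contains $U$ exactly once. Therefore
\begin{equation}\label{split35}
\Omega_0=c\sum_{i=1}^3\theta_i\wedge*J_i+\Omega',\qquad\Omega'\in\Lambda^2U\otimes\Lambda^2W,
\end{equation}
where $*$ is the Hodge star of $W$. Here $c\ne0$, since $\Omega'\wedge\Omega'=0$.

Let $N=\theta_1\otimes w_1+\theta_2\otimes w_2$. Then $N\Omega'\in\theta_{123}\wedge W$, and modulo $\theta_3$ we have
\[
N\Omega_0\equiv-c\,\theta_{12}\wedge(\iota_{w_1}{*J_2}-\iota_{w_2}{*J_1})=0
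\]
by the first identity in \eqref{J}. So $(\theta_3,N)$ is a shear of $\Omega_0$. By the second identity its axis is $\pm2c\,\theta_{123}\wedge w_5$. The $SO(3)$-orbit of this axis spans the irreducible module $\Lambda^3U\wedge W$ and has average zero. It follows that \emph{every element of $\Lambda^3U\wedge V^*$ is a sum of axes of shears whose three covectors span $U$}.

\emph{Step 2: the case $\Phi=\Omega_0$.} The last statement holds for every $K$-translate of $U$, so we may assume $\xi\in U$. Let $\psi$ be the restriction of $\Omega_0$ to $\ker\xi$. By \eqref{split35} we have $\theta_{123}\wedge\Omega_0=0$, so $U/\R\xi$ is one of the planes in Theorem~\ref{g2} iii). The stabilizer of $\xi$ in $K$ is a maximal compact subgroup of $G_2^*$. Hence all these planes come from $K$-translates of $U$ containing $\xi$. Their area elements span a non-zero invariant subspace of $\Lambda^2_{14}$, and thus all of it. By Theorem~\ref{g2} ii), the spaces $\Lambda^3(kU)\wedge V^*$ with $k\in K$ and $\xi\in kU$ span $\xi\wedge\psi^\perp=Z(\Omega_0,\xi)$.

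Consequently there are finitely many shears $(\zeta_j,N_j)$ of $\Omega_0$, $1\le j\le m$, each having $\xi$ in the span of its three covectors, whose axes generate $Z(\Omega_0,\xi)$ as a convex cone.

\emph{Step 3: perturbation.} By $G$-invariance and the transitivity of $K$, it suffices to treat one covector $\xi$ and forms $\Phi$ near $\Omega_0$. Let $(\zeta,N)$ be one of the shears of Step 2, and let $A$ be given by Lemma~\ref{persist}. For $k\in K$ put $A_k=kA(k^{-1}\Phi)$. Then $(k\zeta,A_kNA_k^{-1})$ is a shear of $\Phi$ whose axis is divisible by $A_k\xi$. When $\Phi=\Omega_0$ we have $A_k=k$, so $k\mapsto\R A_k\xi$ is a submersion to projective space. The implicit function theorem gives a smooth $k(\Phi)$ with $k(\Omega_0)=1$ and $A_k\xi\in\R\xi$.

We thus obtain $m$ shears of $\Phi$, smooth in $\Phi$, with axes in $Z(\Phi,\xi)$. For $\Phi$ near $\Omega_0$ the convex hull of these axes contains a ball of fixed radius about the origin of $Z(\Phi,\xi)$. Rescaling the $N_j$ finishes the proof.
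\end{proof}

\begin{cor}\label{normal}
There are $r_0>0$, covectors $\zeta_1,\dots,\zeta_{m'}$, and smooth maps $N_j(\Phi)$ and $b_j(\Phi,\nu)>0$, defined for $|\Phi-\Omega_0|\le r_0$ and for $\nu\in\Nor_{\Pi\Phi}$ with $|\nu|_{g_{\Pi\Phi}}\le2$, such that $(\zeta_j,N_j(\Phi))$ is a shear of $\Phi$ and the axes satisfy
\[
\sum_{j=1}^{m'}b_j(\Phi,\nu)^2D_j(\Phi)-\nu\in T_{\Pi\Phi}\Orb.
\]
\end{cor}

\begin{proof}
If $\xi(u)=1$, then $\xi\wedge\Lambda^3=Z(\Omega_0,\xi)\oplus\R\,\xi\wedge\iota_u\Omega_0$, and the last summand is tangent to $\Orb$. The spaces $\xi\wedge\Lambda^3$ span $\Lambda^4$. By Proposition~\ref{span}, there are finitely many shears of $\Omega_0$ such that the normal components $D_j^\perp$ of their axes generate $\Nor_{\Omega_0}$ as a convex cone. Equivalently, the linear map $(c_j)\mapsto\sum c_jD_j^\perp$ is onto and its kernel contains a vector with positive entries.

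Extend the shears by Lemma~\ref{persist}. For $\Phi$ near $\Omega_0$ this linear map has a right inverse and a positive kernel vector, both smooth in $\Phi$. Define $(b_j^2)$ to be the right inverse applied to $\nu$, plus a large fixed multiple of the kernel vector.
\end{proof}

\section{Closed forms near the orbit}\label{s:approx}

We begin with two elementary tools. Let $z$ be a linear function in a chart, $\zeta=dz$, and let $w$ be a constant vector with $\zeta(w)=1$. Let $H(\varphi)$ be a 4-form with compact support in the chart which is divisible by $\zeta$, and is smooth, $2\pi$-periodic and of mean zero in an auxiliary variable $\varphi$. If $\widehat H$ is its primitive in $\varphi$ of mean zero, then
\begin{equation}\label{osc}
\beta=\lambda^{-1}\iota_w\widehat H(\lambda z)\qquad\text{satisfies}\qquad d\beta=H(\lambda z)+\lambda^{-1}(d_M\iota_w\widehat H)(\lambda z),
\end{equation}
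where $d_M$ is the exterior derivative at fixed $\varphi$. If $(\zeta,N)$ is a field of shears of $\Phi$ with axis $D$, and $a$ is a function with compact support, we may take
\begin{equation}\label{wave}
H=sN\Phi+(s^2-a^2)D=e^{sN}\Phi-(\Phi+a^2D),\qquad s=\sqrt2\,a\cos\varphi.
\end{equation}

The second tool is that every open cover of a compact subset of $P\times M$ has a finite open refinement which can be coloured with $\mathsf d+1$ colours, so that sets of the same colour are disjoint. One takes the open stars of the barycentric subdivision of a fine triangulation.

\begin{prop}\label{step}
Let $\varepsilon\le\varepsilon_1$ and let $\Phi$ be a section of $\Orb_\varepsilon$, not necessarily closed. Let $B$ be a coordinate ball and $\xi=dx^1$. Let $E$ be a 4-form and $\tau$ a 7-form, both divisible by $\xi$ and compactly supported in $P^\circ\times B$, such that
\[
\mu=(\Phi+E)^2+d\tau>0.
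\]
Then for every $\eta>0$ there is a 3-form $\beta$, compactly supported in $P^\circ\times B$, such that $\Phi'=\Phi+E+d\beta$ is a section of $\Orb_\varepsilon$, homotopic to $\Phi$ through such sections, and
\[
\|\beta\|_0<\eta,\qquad\|\Phi'^2-\mu\|_0<\eta.
\]
\end{prop}

\begin{proof}
\emph{Step 1: the case $\tau=0$ and $\Phi\wedge E=0$.} Let $\eta'>0$. The constants in the $O(\eta')$ terms below do not depend on $\eta'$. At each point of the support of $E$ apply Proposition~\ref{span}. Extend the shears to a neighbourhood by Lemma~\ref{persist}, keeping the covectors $\zeta_j$ constant in the chart. After refining, we get a coloured finite cover of the support of $E$ by open sets $U_l\subset P^\circ\times B$, and shears $(dz_{lj},N_{lj})$ of $\Phi$ on $U_l$, whose axes satisfy
\[
\Big|E-\sum_{j=1}^mD_{lj}\Big|<\eta',\qquad|\xi\wedge D_{lj}|<\eta'.
\]
The $N_{lj}$ are bounded independently of $\eta'$. Choose smooth $\chi_l$ with compact support in $U_l$ such that $\sum\chi_l^2\le1$, with equality on the support of $E$. For each colour $c$ and each $j\leq m$ fix a smooth $2\pi$-periodic function $\rho_{cj}$ of mean square $1$, these functions having pairwise disjoint supports.

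Let $c(l)$ be the colour of $U_l$. Apply \eqref{osc} with $z=x^1$ to
\[
H=\sum_{l,j}\big(\rho_{c(l)j}(\varphi)^2-1\big)\chi_l^2\ \xi\wedge\iota_{\partial_1}D_{lj}.
\]
Since $\xi\wedge\iota_{\partial_1}D_{lj}=D_{lj}+O(\eta')$, for large $\lambda$ we obtain $\beta_1=O(\eta')$ with
\[
E+d\beta_1=\sum_{l,j}a_{lj}^2D_{lj}+O(\eta'),\qquad a_{lj}=\rho_{c(l)j}(\lambda x^1)\chi_l.
\]
The functions $a_{lj}$ have pairwise disjoint supports. Keep $\lambda$ fixed, and apply \eqref{osc} to \eqref{wave} for each pair $(l,j)$, with a sufficiently large frequency $\lambda'$. This gives $\beta=O(\eta')$ with
\[
\Phi+E+d\beta=e^S\Phi+O(\eta'),\qquad S=\sum_{l,j}\sqrt2\,a_{lj}\cos(\lambda'z_{lj})N_{lj}.
\]
The endomorphism $S$ is trace-free and bounded independently of $\eta'$. Thus $(e^S\Phi)^2=\Phi^2=\mu$, and $e^S\Phi$ takes values in a compact subset of $\Orb_\varepsilon$ independent of $\eta'$. For small $\eta'$ all claims follow. The homotopy is $e^{tS}\Phi$, $0\le t\le1$, followed by a short segment.

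\emph{Step 2: the case $\tau=0$.} Write $(\Phi+E)^2=(1+f)\Phi^2$, so that $1+f>0$. The elements $1+tf\,\xi\otimes\partial_1$, $0\le t\le1$, belong to $G$. They deform $\Phi$ to
\[
\Phi_1=\Phi+f\,\xi\wedge\iota_{\partial_1}\Phi,\qquad\Phi_1^2=(1+f)\Phi^2.
\]
The form $E_1=\Phi+E-\Phi_1$ is divisible by $\xi$, and $(\Phi_1+E_1)^2=\Phi_1^2$. Hence $\Phi_1\wedge E_1=0$, and Step 1 applies.

\emph{Step 3: the general case.} We first find 3-forms $\sigma_1,\sigma_2$, compactly supported in $P^\circ\times B$, with
\begin{equation}\label{sigma}
\xi\wedge\sigma_1\wedge\Phi=\xi\wedge\sigma_2\wedge\Phi=0,\qquad\xi\wedge\sigma_1\wedge\sigma_2=-\tau.
\end{equation}
Since $P\times B$ is contractible, there is a frame of $\ker\xi$ in which the restriction of $\Phi$ is a constant split form $\psi$. The 3-forms on $\R^7$ divisible by some covector make up a set of dimension $21$, while $\dim\psi^\perp=34$. So we can fix $\sigma_0\in\psi^\perp$ divisible by no covector.

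The map $\sigma_0\wedge\cdot:\psi^\perp\to\Lambda^6(\R^7)^*$ is onto. Otherwise there would be a covector $\theta\neq0$ with $\theta\wedge\sigma_0\in\R\psi$. Then $\psi$ would be divisible by $\theta$, which is impossible for a form with open orbit. Take $\sigma_1=\chi\sigma_0$, where the cut-off function $\chi$ equals $1$ on the support of $\tau$, and obtain $\sigma_2$ from $\tau$ by a right inverse of this map. This gives \eqref{sigma}.

Put $\sigma=\cos\varphi\,\sigma_1+\sin\varphi\,\sigma_2$, and denote $\partial/\partial\varphi$ by a dot. The mean value of $2\xi\wedge\dot\sigma\wedge d_M\sigma$ is
\[
\xi\wedge(\sigma_2\wedge d\sigma_1-\sigma_1\wedge d\sigma_2)=-d(\xi\wedge\sigma_1\wedge\sigma_2)=d\tau.
\]
So there is a function $u$, periodic in $\varphi$ and compactly supported in $P^\circ\times B$, with
\[
\dot u\,\Phi^2=d\tau-2\xi\wedge\dot\sigma\wedge d_M\sigma.
\]
Let $\varrho=u\,\iota_{\partial_1}\Phi$, so that $2\xi\wedge\dot\varrho\wedge\Phi=\dot u\,\Phi^2$. Set $\beta_0=\lambda^{-1/2}\sigma+\lambda^{-1}\varrho$, evaluated at $\varphi=\lambda x^1$. Then $\Phi+E+d\beta_0=\Phi_2+E_2$, where
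\[
\Phi_2=\Phi+\lambda^{-1/2}d_M\sigma+\lambda^{-1}d_M\varrho,\qquad E_2=E+\xi\wedge(\lambda^{1/2}\dot\sigma+\dot\varrho).
\]
In the square of this form the term of order $\lambda^{1/2}$ vanishes by \eqref{sigma}, and we find
\[
(\Phi_2+E_2)^2=(\Phi+E)^2+2\xi\wedge\dot\varrho\wedge\Phi+2\xi\wedge\dot\sigma\wedge d_M\sigma+O(\lambda^{-1/2})=\mu+O(\lambda^{-1/2}).
\]
For large $\lambda$ this is positive, $\beta_0$ is small, and the segment from $\Phi$ to $\Phi_2$ lies in $\Orb_\varepsilon$. Since $E_2$ is divisible by $\xi$, Step 2 completes the proof.
\end{proof}

\begin{prop}\label{approx}
Let $\Omega$ be a section of $\Orb$, and let $\alpha$ be a closed 4-form with $\int_M\alpha^2>0$. Suppose that $\alpha=\Omega$ outside a compact subset of $P^\circ$. Then for all $\varepsilon\in(0,\varepsilon_1]$ and $\eta>0$ there is a 3-form $\beta$, compactly supported in $P^\circ\times M$, such that $\|\beta\|_0<\eta$ and $\alpha+d\beta$ is homotopic to $\Omega$ through sections of $\Orb_\varepsilon$.
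\end{prop}

\begin{proof}
Consider pairs $(\Psi,\mu)$ consisting of a 4-form and a positive 8-form. Call such a pair \emph{attainable} if for every $\eta>0$ there is $\beta$, compactly supported in $P^\circ\times M$, such that $\Phi=\Psi+d\beta$ is homotopic to $\Omega$ through sections of $\Orb_\varepsilon$, $\|\beta\|_0<\eta$ and $\|\Phi^2-\mu\|_0<\eta$. The pair $(\Omega,\Omega^2)$ is attainable.

Let $E$ and $\tau$ be compactly supported in $P^\circ\times B$ for a coordinate ball $B$, and divisible by the same coordinate differential. We claim that the move
\begin{equation}\label{move}
(\Psi,\mu)\longmapsto(\Psi+E,\ \mu+2\Psi\wedge E+d\tau)
\end{equation}
preserves attainability, provided that the new 8-form is positive. Indeed, for $\Phi=\Psi+d\beta$ as above,
\[
(\Phi+E)^2+d(\tau-2\beta\wedge E)=\Phi^2+2\Psi\wedge E+d\tau+2\beta\wedge dE=\mu+2\Psi\wedge E+d\tau+O(\eta).
\]
For small $\eta$ we can therefore apply Proposition~\ref{step}, with $\tau-2\beta\wedge E$ in place of $\tau$.

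It follows that if $(\Psi,\mu)$ is attainable, so is $(\Psi,\mu')$ for every positive $\mu'$ which has the same integral as $\mu$ and agrees with it outside a compact subset of $P^\circ$. To see this, write $\mu'-\mu=d\tau$ by Hodge theory, and split $\tau$ into coordinate monomials by a partition of unity. Then add these monomials, each divided by a large integer $n$, cyclically $n$ times. All intermediate 8-forms are close to the segment from $\mu$ to $\mu'$, hence positive.

Next we join $\Omega$ to $\alpha$ by a continuous path $\Psi_t$ with $\int_M\Psi_t^2>0$. In a chart let $\Theta$ be a multiple of $\chi\cos(\lambda x^1)(dx^{1234}+dx^{5678})$, where $\chi$ is a bump function, normalized by $\int\Theta^2=1$. As $\lambda\to\infty$, the integrals of $\Theta\wedge\Omega$ and $\Theta\wedge\alpha$ tend to zero uniformly in $p$. Let $\vartheta$ be a function with compact support in $P^\circ$, equal to $1$ wherever $\alpha\ne\Omega$, and put
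\[
\Psi_t=(1-t)\Omega+t\alpha+L\vartheta\sqrt{t(1-t)}\,\Theta.
\]
Then
\[
\int_M\Psi_t^2=(1-t)^2\int_M\Omega^2+t^2\int_M\alpha^2+t(1-t)\Big(2\int_M\Omega\wedge\alpha+L^2\vartheta^2\Big)+o(1),
\]
which is positive if first $L$ and then $\lambda$ are large.

For a 4-form $\Psi$ let $\mu(\Psi)$ be the constant multiple of $\Omega^2$ with the same integral as $\Psi^2$. Subdivide the path finely and split each increment into coordinate monomials by a fixed partition of unity. We get forms $\Omega=\Psi^{(0)},\dots,\Psi^{(n)}=\alpha$ whose differences $E_k=\Psi^{(k+1)}-\Psi^{(k)}$ are monomials supported in coordinate balls, and for which
\[
\mu(\Psi^{(k)})>0,\qquad\mu(\Psi^{(k)})+2\Psi^{(k)}\wedge E_k>0.
\]
Since $E_k^2=0$, the second form has the same integral as $\mu(\Psi^{(k+1)})$. By \eqref{move} with $\tau=0$ and the observation following it, all pairs $(\Psi^{(k)},\mu(\Psi^{(k)}))$ are attainable. The case $k=n$ is the assertion.
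\end{proof}

\section{From approximate to exact solutions}\label{s:exact}

Proposition~\ref{approx} gives no control of the metric or of its derivatives as $\varepsilon\to0$. For this reason it matters that the constant $\varepsilon_2$ below depends only on $\mathsf d$.

\begin{prop}\label{exact}
There is $\varepsilon_2=\varepsilon_2(\mathsf d)\in(0,\varepsilon_1)$ with the following property. Let $\Phi_0$ be a closed section of $\Orb_{\varepsilon_2}$ which lies in $\Orb$ outside a compact subset of $P^\circ$. Then for every $\eta>0$ there is a smooth closed section
\[
\Omega'=\Phi_0+d\beta+\gamma,\qquad\|\beta\|_0<\eta,\quad\|\gamma\|_0<\eta,
\]
of $\Orb$, homotopic to $\Phi_0$ through sections of $\Orb_{\varepsilon_1}$. The forms $\beta$ and $\gamma$ vanish outside a compact subset of $P^\circ$.
\end{prop}

The first half of the proof is the following lemma.

\begin{lemma}\label{nash}
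If $\varepsilon_2(\mathsf d)$ is small enough, there are $\kappa\in(0,1)$ and smooth forms $\Phi_k=\Phi_0+d\beta_k$ which converge in $C^\kappa$ to a section of $\Orb$. They satisfy $\|\beta_k\|_0<\eta$, the $\beta_k$ vanish outside a fixed compact subset of $P^\circ$, and $|\Phi_k-\Phi_0|\le2C_0\sqrt{\varepsilon_2}$ in the metric $g_{\Pi\Phi_0}$, where $C_0$ depends only on $\mathsf d$.
\end{lemma}

\begin{proof}
Near each point of $P\times M$ choose coordinates on $M$ in which $\Pi\Phi_0=\Omega_0$ at that point. For small $\varepsilon_2$ we obtain a coloured finite cover of $P\times M$ by sets $U_l$, each with coordinates in which $|\Phi_0-\Omega_0|<r_0/2$. Fix smooth $\chi_l$ with compact support in $U_l$ and $\sum\chi_l^2=1$. Choose continuous functions $\vartheta_k:P\to[0,1]$, all supported in one compact subset of $P^\circ$, such that $\vartheta_0=1$ wherever $\Phi_0$ is not a section of $\Orb$, and $\vartheta_{k+1}=1$ on the support of $\vartheta_k$.

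In this proof $O(\cdot)$ refers to the metric $g_{\Pi\Phi_0}$, with constants depending only on $\mathsf d$. The constants $C$ and $C_r$ may depend on $\Phi_0$ and on the cover, but not on $k$ or on the large number $L$ below.

Let $\delta_0=\varepsilon_2$ and $\delta_{k+1}=\delta_k^{4/3}$. Suppose that $\Phi_k$ has been constructed, that it is a section of $\Orb_{\delta_k}$ with $|\Phi_k-\Omega_0|<3r_0/4$ on each $U_l$, and that it equals $\Phi_0$ where $\vartheta_k<1$. Write $\delta=\delta_k$ and
\[
\lambda_i=(L\delta^{-2})^{i+1}(1+\|\Phi_k\|_1),\qquad i\ge0.
\]

\emph{Smoothing.} Let $\Delta$ be the Hodge Laplacian of the background metric, and put
\[
\Psi_0=\Phi_k+\vartheta_k\big(e^{-\Delta/\lambda_0^2}\Phi_k-\Phi_k\big).
\]
The standard heat kernel estimates give $\|\Psi_0-\Phi_k\|_0\le C\delta^2/L$ and $\|\Psi_0\|_r\le C_r\lambda_0^r$. The difference $\Psi_0-\Phi_k$ is exact, and its Hodge primitive is also bounded by $C\delta^2/L$. We take $L$ so large that all errors of this size are $O(\delta^2)$.

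\emph{Amplitudes.} Using Corollary~\ref{normal} in the coordinates of $U_l$, set
\[
a_{lj}=\vartheta_k\chi_l\sqrt\delta\;b_j\big(\Psi_0,\nu(\Psi_0)/\delta\big).
\]
Then $a_{lj}=O(\delta^{1/2})$ and $\|a_{lj}\|_r\le C_r\lambda_1^r$. Terms with the same $j$ and the same colour have disjoint supports, and we treat them as one. This leaves $n=(\mathsf d+1)m'$ terms, whose amplitudes, shears and axes we denote by $a_i$, $(\zeta_i,N_i(\cdot))$ and $D_i(\cdot)$.

The normal component of $\sum a_i^2D_i(\Psi_0)$ is $\vartheta_k^2\nu(\Psi_0)$. This equals $\nu(\Psi_0)+O(\delta^2)$, because $\Phi_k$ lies in $\Orb$ where $\vartheta_k<1$. Hence $\Psi_0-\sum a_i^2D_i(\Psi_0)$ differs from $\Pi\Psi_0$ by a tangent vector of size $O(\delta)$ and an error $O(\delta^2)$. It is therefore within $O(\delta^2)$ of $\Orb$.

\emph{Corrugations.} We construct $\Psi_1,\dots,\Psi_n$ such that $\|\Psi_i\|_r\le C_r\lambda_{i+1}^r$ for all $r$, and
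\begin{equation}\label{induct}
\Psi_i=\Psi_0+O(\delta^{1/2}),\qquad\Psi_i=\Xi_i+\sum_{i'>i}a_{i'}^2D_{i'}(\Psi_0)+O(\delta^{3/2}),
\end{equation}
where $\Xi_i$ takes values in $\Orb$. We have just checked this for $i=0$. Given $\Psi_{i-1}$, apply \eqref{osc} to \eqref{wave} with the shear $N=N_i(\Psi_{i-1})$ of $\Psi_{i-1}$, the amplitude $a_i$ and the frequency $\lambda_{i+1}$. Let $\Psi_i$ be the sum of $\Psi_{i-1}$ and the resulting exact form. The primitive and the error term in \eqref{osc} are bounded by $C\lambda_i/\lambda_{i+1}=C\delta^2/L$, and the derivative bounds for $\Psi_i$ follow from the chain rule. Thus
\[
\Psi_i=\Psi_{i-1}+(e^{sN}-1)\Psi_{i-1}-a_i^2D_i(\Psi_{i-1})+O(\delta^2),\qquad s=O(\delta^{1/2}).
\]
Now $\Psi_{i-1}-\Xi_{i-1}=O(\delta)$ and $D_i(\Psi_{i-1})-D_i(\Psi_0)=O(\delta^{1/2})$. So \eqref{induct} holds with $\Xi_i=e^{sN}\Xi_{i-1}$.

\emph{Convergence.} Put $\Phi_{k+1}=\Psi_n$. For a constant $C_0=C_0(\mathsf d)$ we have shown that $\Phi_{k+1}$ is a section of $\Orb_{C_0\delta_k^{3/2}}$, and that
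\[
|\Phi_{k+1}-\Phi_k|\le C_0\delta_k^{1/2},\qquad1+\|\Phi_{k+1}\|_1\le C(L\delta_k^{-2})^{n+2}(1+\|\Phi_k\|_1).
\]
Choose $\varepsilon_2$ so small that $C_0\varepsilon_2^{1/6}\le1$, that $\sum\delta_k^{1/2}\le2\sqrt{\varepsilon_2}$, and that $C_0\sqrt{\varepsilon_2}$ is small compared with $r_0$ and $\varepsilon_1$. These conditions involve only $\mathsf d$. They keep all the forms above in the domain of Corollary~\ref{normal}, and they allow the induction to continue.

Since $\delta_0\cdots\delta_{k-1}\ge\delta_k^3$, and $\delta_k$ decays faster than any geometric sequence, we have $\|\Phi_k\|_1\le C'\delta_k^{-A}$ with $A=6n+13$ and $C'$ independent of $k$. By interpolation,
\[
\|\Phi_{k+1}-\Phi_k\|_{C^\kappa}\le C''\delta_k^{(1-\kappa)/2-4A\kappa/3},
\]
which is summable for small $\kappa$. The limit takes values in $\Orb$ because $\delta_k\to0$. Finally, the primitives add up to at most $CL^{-1}\sum\delta_k^2$, which is less than $\eta$ for large $L$.
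\end{proof}

\begin{proof}[Proof of Proposition~\ref{exact}]
Let $\Phi_k$ be given by Lemma~\ref{nash}. Put $\Omega=\Pi\Phi_k$, $\nu=\nu(\Phi_k)$ and $g=g_\Omega$. These are smooth. As $k\to\infty$, the tensors $\Omega$, $g$ and $g^{-1}$ stay bounded in $C^\kappa$, while $\|\nu\|_{C^\kappa}\to0$. Self-duality will refer to $g$. By Lemma~\ref{tube}, $\nu$ is self-dual and $F$ defines a map of bundles.

The Hodge decomposition of a self-dual 4-form is $\sigma=\sigma_H+db+*db$, with $\sigma_H$ harmonic. Define
\[
T\sigma=db-*db.
\]
Then $T\sigma$ is anti-self-dual, and $\sigma+T\sigma=\sigma_H+2db$ is closed.

We claim that $T$ is bounded on $C^\kappa$, uniformly in $k$ and $p$. Choose $b$ coexact for the background metric, whose codifferential we denote by $d_0^*$. Then $\|b\|_{L^2}\le C\|db\|_{L^2}\le C\|\sigma\|_{L^2}$, and for every 3-form $b'$,
\[
(db,db')_{L^2(g)}+(d_0^*b,d_0^*b')_{L^2}=(\sigma,db')_{L^2(g)}.
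\]
This is a system in divergence form which satisfies the Legendre--Hadamard condition uniformly and has coefficients bounded in $C^\kappa$. The Schauder estimate \cite[Chapter~5]{GM} gives $\|b\|_{C^{1,\kappa}}\le C\|\sigma\|_{C^\kappa}$, as claimed.

Since $F$ vanishes to second order, for large $k$ the equation
\begin{equation}\label{fixed}
\sigma=F(T\sigma)-\nu
\end{equation}
has, by the contraction principle, a unique self-dual solution with $\|\sigma\|_{C^\kappa}\le2\sup_p\|\nu\|_{C^\kappa}$. It vanishes for those $p$ for which $\nu=0$. Put $\gamma=\sigma+T\sigma$. The form
\[
\Omega'=\Phi_k+\gamma=\Omega+T\sigma+F(T\sigma)
\]
is closed by the first expression, and lies in $\Orb$ by the second. Fix $k$ so large that $\|\gamma\|_0<\eta$, that the derivative of $F$ along $T\sigma$ has norm at most $1/2$, and that the segment from $\Phi_0$ to $\Omega'$ lies in $\Orb_{\varepsilon_1}$.

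It remains to prove smoothness. In terms of $b\in C^{1,\kappa}$, equation \eqref{fixed} reads
\[
2(db)^+-F\big(2(db)^-\big)=-\nu-\sigma_H,\qquad d_0^*b=0.
\]
The right-hand side and the coefficients are smooth. Pairing these equations with $db'$ and $d_0^*b'$ gives a quasilinear system in divergence form. A 4-form divisible by a covector has square zero, so its self-dual and anti-self-dual parts have equal length. Together with the bound on the derivative of $F$, this shows that the linearized system satisfies the Legendre--Hadamard condition.

The Schauder estimate applied to difference quotients now gives $b\in C^{2,\kappa}$, and by iteration $b$ is smooth. The bounds in each $C^r$ are uniform in $p$. With the uniqueness in \eqref{fixed}, they show that $\Omega'$ depends continuously on $p$ in the $C^\infty$ topology.
\end{proof}

\section{Proofs of Theorems~\ref{main1} and \ref{main2}}\label{s:proofs}

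\begin{proof}[Proof of Theorem~\ref{main1}]
The implications iii)$\Rightarrow$ii)$\Rightarrow$i) are clear. Assume i), and let $\varepsilon=\varepsilon_2(8+b_4(M))$. Proposition~\ref{approx}, with $P$ a point, gives a section $\Phi=\alpha+d\beta$ of $\Orb_\varepsilon$ homotopic to $\Omega$, with $\beta$ as small as we wish.

The correction $\gamma$ in Proposition~\ref{exact} may change the cohomology class, and we compensate for this with a parameter. Let $P=P^\circ$ be a closed ball about $0$ in the space of 4-forms harmonic for the background metric, so small that $\Phi+h$ is a section of $\Orb_\varepsilon$ for all $h\in P$. Proposition~\ref{exact} yields a family of closed structures
\[
\Omega_h'=\Phi+h+d\beta_h+\gamma_h.
\]
For small $\eta$, the harmonic part of $-\gamma_h$ defines a continuous map of $P$ to itself. By Brouwer's theorem it has a fixed point $h$. For this $h$ the form $h+\gamma_h$ is exact. It is small in $C^0$, so it has a primitive which is small in $C^0$. Hence $\Omega_h'$ has the form required in iii). It is homotopic to $\Omega$ through sections of $\Orb_{\varepsilon_1}$, and applying $\Pi$ gives a homotopy through $Sp(2)Sp(1)$ structures.
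\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
The map in the theorem is an embedding. Let $(\Omega_p,a_p)$ be a family in its target, parametrized by a ball $P$, which lies in $\mathcal S_{cl}(M)$ for $p\in\partial P$. We must deform it into $\mathcal S_{cl}(M)$ relative to $\partial P$. After a radial reparametrization, we may assume that it lies in $\mathcal S_{cl}(M)$ near $\partial P$. Let $P^\circ$ be the interior of $P$.

Interpolating between $\Omega_p$ and the harmonic representative of $a_p$ by a cut-off function of $p$, we get closed forms $\alpha_p\in a_p$ equal to $\Omega_p$ near $\partial P$. Apply Proposition~\ref{approx} with $\varepsilon=\varepsilon_2(\mathsf d)$, then Proposition~\ref{exact}, and project the homotopies by $\Pi$. The result is a family $\Omega_p'$ of closed structures, homotopic to $\Omega_p$ relative to $\partial P$. The class $[\Omega_p']$ equals $a_p$ on $\partial P$ and is uniformly as close to $a_p$ as we wish. The segment between these two classes therefore stays in the positive cone, and this completes the deformation.
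\end{proof}

\begin{proof}[Proof of Corollary~\ref{examples}]
a) Embed in $\R^9$ a finite 2-complex with the given fundamental group. The boundary of a regular neighbourhood has the same fundamental group, is stably parallelizable, and has even Euler characteristic. Connected sum with $S^4\times S^4$ or $S^3\times S^5$ preserves these properties, and changes the Euler characteristic by $2$ or $-2$ respectively. We can thus make the Euler characteristic zero and $b_4^+$ arbitrarily large. The resulting manifold $M$ is parallelizable \cite{BK}. By Theorem~\ref{main1} it has a closed structure for which $\mathbf Q$ is trivial.

Suppose this structure were parallel. On a quaternionic K\"ahler manifold $p_1(\mathbf Q)$ is a non-zero multiple of $Scal^2[\Omega]$, see \cite{Sal1}, so $Scal=0$. The curvature $R$ then takes values in $\mathfrak{sp}(2)$, and $(p_1(M)\cup[\Omega])[M]$ is a non-zero multiple of $\int_M|R|^2$. Hence $M$ would be flat, which is impossible once $b_4(M)>70$.

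b) The manifold $Y$ has an $SU(2)$ structure \cite{FKMS}. Therefore $T(Y\times S^1)$ is the sum of a trivial quaternionic line bundle and an $Sp(1)$ bundle, and it has an $Sp(2)$ structure. Since $b_4^\pm(Y\times S^1)=b_3(Y)$, the claim follows from Theorem~\ref{main1}.
\end{proof}

\begin{rmrk}
The correction \eqref{fixed} is not local. Our argument therefore does not decide whether a closed structure prescribed on an open subset of $M$ can be kept unchanged there.
\end{rmrk}

\end{document}
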